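\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Sg}{\Sigma}
\newcommand{\so}{\sigma^{\circ}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ind}{ind}

\title{Proof of the Stable Double Bubble Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, apart from a pair of round spheres, the standard double bubble is the only stable double bubble in $\R^{n+1}$ or $\Sp^{n+1}$. More generally, every stable cluster of at most $n+2$ bubbles has spherical interfaces and connected regions, and it is standard unless it has a nontrivial Jacobi function.
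\end{abstract}

\maketitle

\section{Introduction}

A physical soap film settles into a stable equilibrium, which need not have least area. For one bubble the distinction disappears: Barbosa and do Carmo \cite{BC} showed that the round sphere is the only stable closed hypersurface of constant mean curvature. Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR} proved that the standard double bubble has least area in $\R^3$, and conjectured \cite[\S1]{HMRR} that in every dimension it is also the only stable double bubble. We prove their conjecture, with the obvious exception of two separate bubbles.

\begin{thm*}[see \ref{cor:double}]
In $\R^{n+1}$ and in $\Sp^{n+1}$, $n\ge1$, every stable double bubble is a standard double bubble or a pair of round spheres.
\end{thm*}

This is the case $k=2$ of a theorem that covers every number of bubbles for which a standard cluster exists.

\begin{thm*}[see \ref{th:main}]
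Let $\Sg$ be a stable cluster of $k\le n+2$ bubbles in $\R^{n+1}$ or $\Sp^{n+1}$. Then all $k+1$ regions are connected and $\Sg$ is a spherical Voronoi cluster. In particular, each interface lies in a round sphere or a hyperplane. Either $\Sg$ is standard, or it has a volume-preserving Jacobi function that does not come from a rigid motion.
\end{thm*}

We assume neither symmetry nor connectedness. In $\R^3$, for example, a stable cluster of at most four bubbles obeying Plateau's rules is made of pieces of spheres and planes, and it is standard if it is strictly stable modulo rigid motions. Both theorems hold for immiscible fluids whose interface costs are the edge lengths of a Euclidean simplex. For double bubbles this allows all costs satisfying the strict triangle inequalities.

\medskip\noindent\emph{Previous results.}
The minimization problem is now settled in this range. The double bubble theorem was carried to higher dimensions in \cite{RHLS} and \cite{R}, and to unequal costs by Lawlor \cite{L}. Sullivan's conjecture \cite[Prob.~2]{SM} asserts that standard clusters minimize for all $k\le n+2$. Milman and Neeman \cite{MN1}, \cite{MN2} proved the minimality for $k\le\min(5,n+1)$, and Wang \cite{W1} for $k\le n+1$. Recent preprints of Wang \cite{W2}, of Lu, Wang, Xia and Zhang \cite{LWXZ} and of Xu \cite{X} prove the whole conjecture in $\R^{n+1}$ and $\Sp^{n+1}$. These three papers obtain a global inequality for area from an inequality for first moments. Such an inequality does not exclude stable clusters of larger area.

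Much less was known about stable clusters. Morgan and Wichiramala \cite{MW} classified the stable double bubbles in the plane. In higher dimensions, the instability arguments of \cite{HMRR} and \cite{R} need rotational symmetry. The closest earlier work is that of Milman and Neeman \cite{MN1}, who obtained the spherical Voronoi structure for stable clusters whose regions are all symmetric about one hyperplane; see in particular \cite[Remark~1.10]{MN1}. For a minimizer with $k\le n+1$, such a symmetry comes from cutting and reflecting, but a cluster that is merely stable cannot be treated that way. Standard clusters with $k=n+2$ generally have no such symmetry at all. De Rosa and Tione \cite{DT} classified stationary double bubbles with convex regions. In the converse direction, Milman and Xu \cite{MX} proved that standard clusters are stable.

\medskip\noindent\emph{Our proof.}
The idea is easiest to see for a double bubble in $\R^3$. Let $\psi$ be the signed distance to a plane through the centroids of the three interfaces. Moving the boundary of any one of the three regions with normal speed $\psi$ preserves all volumes to first order. When the three second variations are added, the terms along the singular curves cancel, and the sum is
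\[
-2\int_\Sg|\so|^2\psi^2-4\int_\Sg\Bigl(\frac{\partial\psi}{\partial N}+H\psi\Bigr)^2,
\]
where $\so$ is the trace-free second fundamental form. So stability forces $\so=0$.

With $k$ bubbles there can be $k(k+1)/2$ interfaces, too many for this argument. We therefore let the affine function take values in a Clifford module, of dimension $d$, and multiply it on each interface by a unit vector attached to that interface. The junction terms still cancel, and the volumes now impose only $kd$ conditions. Adding a conformal vector field produces a family of variations with $(n+3)d$ parameters whose second variation is minus a sum of squares (Lemma~\ref{lem:square}). It follows that a stationary cluster with a nonspherical interface has index at least $n+3$ (Proposition~\ref{prop:index}). The equality case then yields the rest of the theorem.

Several ingredients come from Milman and Neeman \cite{MN1}: the use of conformal fields and of linear functions times piecewise constants, the cancellation of junction terms in a trace, the isotropy identity used in Lemma~\ref{lem:square}, and the passage from local to global convexity. Lemma~\ref{lem:nodal} is a nodal domain argument of the kind used in \cite{HMRR} and \cite{MN1}. The new points are the Clifford multiplication, which replaces symmetry, and the sum of squares, which reaches $k=n+2$.

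\medskip\noindent\emph{Open questions.}
We do not prove that every nonstandard stationary Voronoi cluster with $k\le n+2$ is stable. We also do not know whether the interfaces must be spherical when $k=n+3$. Sullivan's computer experiments \cite{Su} indicate a nonspherical interface in a cluster of six bubbles in $\R^3$, which would leave only five bubbles undecided there. In hyperbolic space the terms in Lemma~\ref{lem:square} combine with the wrong sign, and the classification remains open.

\medskip\noindent\emph{Contents.}
Section~2 defines clusters and Section~3 sets up the second variation. Section~4 proves the index estimate. Sections~5 and~6 establish connectedness and the Voronoi structure, and Section~7 assembles the theorems.

\section{Clusters}

Throughout, $M$ is $\R^{n+1}$ or the unit sphere $\Sp^{n+1}\subset\R^{n+2}$, with $n\ge1$, and $K\in\{0,1\}$ is its curvature. A \emph{cluster of $k\ge1$ bubbles} is a compact set $\Sg\subset M$ together with a partition of $M\setminus\Sg$ into nonempty open \emph{regions} $R_0,\dots,R_k$, of which $R_1,\dots,R_k$ are bounded. We require that $\Sg$ be a disjoint union $\Sg^*\cup C\cup Z$ as follows.
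\begin{itemize}
\item[(a)] The set $\Sg^*$ is open and dense in $\Sg$. Near each of its points, $\Sg$ is a smooth hypersurface separating two different regions.
\item[(b)] Near each point of $C$, $\Sg$ consists of three sheets that are smooth up to their common boundary $C$, meet at nonzero angles, and separate three different regions.
\item[(c)] The set $Z$ is compact and is a countable union of compact sets of finite $\Ha^{n-2}$ measure. There is a constant $c$ with $\Ha^n(\Sg\cap B(p,r))\le cr^n$ for all $p\in Z$ and $r>0$. If $n=1$, then $Z$ is empty.
\end{itemize}
In particular $\Ha^n(\Sg)<\infty$ and $\Ha^{n-1}(Z)=0$. The smooth double bubbles of \cite{HMRR} are clusters with $Z=\emptyset$. For soap bubble clusters in $\R^3$, $Z$ is the finite set of tetrahedral points \cite{T}. Area-minimizing clusters in any dimension also fit the definition; see \cite[\S2]{MN1}.

The \emph{interface} $\Sg_{ij}$ is the part of $\Sg^*$ between $R_i$ and $R_j$. Its unit normal $N_{ij}$ points into $R_i$. With respect to this normal it has second fundamental form $\sigma$, mean curvature $H_{ij}=\frac1n\operatorname{tr}\sigma$, and trace-free part $\so$. Thus $|\sigma|^2=|\so|^2+nH^2$. We drop the indices when no confusion can result.

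Fix affinely independent points $z_0=0,z_1,\dots,z_k$ in a $k$-dimensional Euclidean space $E$, and put
\[
a_{ij}=|z_i-z_j|,\qquad e_{ij}=(z_i-z_j)/a_{ij}.
\]
The number $a_{ij}$ is the cost per unit area of $\Sg_{ij}$. Ordinary soap bubbles correspond to a regular simplex, with all $a_{ij}=1$. For a function $F$ that does not depend on the choice of normal, we write
\[
\int_\Sg F=\sum_{i<j}a_{ij}\int_{\Sg_{ij}}F\,d\Ha^n .
\]

\begin{lem}\label{lem:cut}
{\rm(i)} There are Lipschitz functions $\eta_m\colon M\to[0,1]$ that vanish near $Z$, equal $1$ at distance at least $1/m$ from $Z$, and satisfy $\int_\Sg|\nabla\eta_m|^2\to0$.

{\rm(ii)} The set $M\setminus Z$ is simply connected and $M\setminus(C\cup Z)$ is connected. In particular, the graph on $\{0,\dots,k\}$ whose edges are the nonempty interfaces is connected.
\end{lem}

\begin{proof}
Let $Z'\subset Z$ be compact with $\Ha^{n-2}(Z')<\infty$. It can be covered by finitely many arbitrarily small balls $B(p_l,r_l)$, $p_l\in Z'$, with $\sum r_l^{n-2}\le c_1$. Take the maximum of the piecewise linear radial functions that equal $1$ on $B(p_l,r_l)$ and $0$ outside $B(p_l,2r_l)$. This function $\chi$ equals $1$ near $Z'$ and has $\int_\Sg|\nabla\chi|^2\le c_2$, where $c_2$ does not depend on the size of the balls. Choose $h$ such functions, each supported in the interior of the set where the preceding one equals $1$. Their gradients have disjoint supports, so their average has Dirichlet integral at most $c_2/h$.

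Now do this for the $l$th compact piece of $Z$, with Dirichlet integral less than $2^{-l}/m$ and support within distance $1/m$ of $Z$. By compactness, the maximum of finitely many of these functions equals $1$ near $Z$. Subtracting it from $1$ gives $\eta_m$.

For (ii), work in Euclidean or stereographic coordinates. A closed set of $\Ha^s$ measure zero misses almost every translate of a smooth disc of dimension $n+1-s$. So paths can be moved off $C\cup Z$, and two-dimensional discs can be moved off $Z$.
\end{proof}

We use the classical description of spheres by spacelike vectors. Let $\LL$ be $\R^{n+3}$ with a scalar product of signature $(n+2,1)$. For the sphere, take
\[
\ip{(x,t)}{(x,t)}=|x|^2-t^2,\qquad p=(x,1),\qquad \omega=(0,1).
\]
For Euclidean space, take
\[
\ip{(x,t,t')}{(x,t,t')}=|x|^2-2tt',\qquad p=(x,1,\tfrac12|x|^2),\qquad \omega=(0,0,1).
\]
In both cases $x\mapsto p$ identifies $M$ isometrically with the set of null vectors satisfying $\ip p\omega=-1$, and $\ip\omega\omega=-K$. The Killing fields of $M$ are the fields $p\mapsto\Lambda p$, where $\Lambda$ is a skew endomorphism of $\LL$ with $\Lambda\omega=0$. On an interface we put
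\[
Y=N+Hp,\qquad\text{so that}\qquad \ip YY=1,\quad\ip Yp=0,\quad\ip Y\omega=-H.
\]
If $H$ is constant and $\so=0$, then $Y$ is locally constant. The interface then lies locally in the sphere or hyperplane $\ip Y\cdot=0$, and $\ip Y\cdot$ is positive on the side to which $N$ points. We call a cluster \emph{spherical} if $Y$ is locally constant on every interface.

A cluster is \emph{spherical Voronoi}, in the terminology of \cite{MN1}, if there are $Y_0,\dots,Y_k\in\LL$ with
\begin{equation}\label{eq:vor}
R_i=\{p\in M:\ip{Y_i}p>\ip{Y_j}p\text{ for all }j\ne i\}.
\end{equation}
In $\R^{n+1}$, each $\ip{Y_i}p$ is an affine function plus a multiple of $|x|^2$. The cluster is \emph{standard} if the $Y_i$ can be chosen with $\ip{Y_i-Y_j}{Y_i-Y_j}=a_{ij}^2$ for all $i,j$. Equivalently, it is a M\"obius or stereographic image of the partition of $\Sp^{n+1}$ according to which $z_i\cdot x$ is largest, where $E\subset\R^{n+2}$. For unit costs these are Sullivan's standard clusters. For $k=2$ they consist of three spherical caps with a common boundary.

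\section{Variation formulae}

Near a point of $C$ with regions $R_i,R_j,R_l$, let $\alpha$ run over the cyclically ordered pairs $ij,jl,li$. Let $\nu_\alpha$ be the inner conormal of the corresponding sheet, and put $\kappa_\alpha=\sigma_\alpha(\nu_\alpha,\nu_\alpha)$. One and the same quarter turn of the normal plane of $C$ takes each $\nu_\alpha$ to $N_\alpha$.

A cluster is \emph{stationary} if there are constants $P_0=0,P_1,\dots,P_k$, the pressures, such that
\begin{equation}\label{eq:stat}
a_{ij}H_{ij}=P_i-P_j\quad\text{on }\Sg_{ij},\qquad \sum_\alpha a_\alpha N_\alpha=0\quad\text{on }C.
\end{equation}
These are the usual conditions for criticality of the total cost under the volume constraints. From now on all clusters are stationary. The angles along $C$ are then determined by the costs, and $\sum a_\alpha\nu_\alpha=0$ and $\sum a_\alpha Y_\alpha=0$ on $C$.

Let $X$ be a smooth vector field on $M$. Every region, and every component of a region, has finite perimeter, so the Gauss--Green formula applies to it. Thus
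\begin{equation}\label{eq:gg}
\sum_{j\ne i}\int_{\Sg_{ij}}\ip X{N_{ij}}\,d\Ha^n=-\int_{R_i}\dv X\qquad(i\ge1).
\end{equation}
Apply the divergence theorem on the interfaces to $\eta_mX$, and let $m\to\infty$. The terms on $C$ cancel, and we obtain
\begin{equation}\label{eq:first}
\int_\Sg\dv_\Sg X=-n\int_\Sg H\ip XN=n\sum_{i\ge1}P_i\int_{R_i}\dv X .
\end{equation}
For a gradient field, the first equality says that $\int_\Sg\Delta f=0$ for every smooth function $f$ on $M$. Here $\Delta$ is the Laplacian of the interfaces, and $\nabla$ likewise denotes their gradient.

A \emph{normal function} is a family $u_{ij}=-u_{ji}$ of functions on the interfaces, locally Lipschitz up to $C$, with $\sum a_\alpha u_\alpha=0$ on $C$. At each point of $C$ there is then a unique vector $X_u$ normal to $C$ with $\ip{X_u}{N_\alpha}=u_\alpha$ for all $\alpha$. A normal function is \emph{admissible} if it vanishes near $Z$. For bounded $u$, the first variation of the volumes is
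\[
\dot v_i(u)=-\sum_{j\ne i}\int_{\Sg_{ij}}u_{ij}\,d\Ha^n,\qquad i=0,\dots,k.
\]
These numbers add up to zero, so $\dot v$ has rank at most $k$.

The second variation is computed in \cite[\S3]{HMRR}. Multiplying the contribution of each sheet by its cost gives the form
\begin{equation}\label{eq:Q}
Q(u,w)=\int_\Sg\bigl\{\ip{\nabla u}{\nabla w}-(|\sigma|^2+nK)uw\bigr\}-\int_Cb(X_u,X_w),
\end{equation}
where
\[
b(X,X')=\sum_\alpha a_\alpha\kappa_\alpha\ip X{\nu_\alpha}\ip{X'}{N_\alpha}.
\]
It is defined whenever one of $u,w$ is admissible, and we write $Q(u)=Q(u,u)$. The antisymmetric part of $b$ is proportional to $\sum a_\alpha\kappa_\alpha$. This sum vanishes, because $\sum a_\alpha H_\alpha=0$ and $\sum a_\alpha\sigma_\alpha(T,T)=\ip{D_TT}{\sum a_\alpha N_\alpha}=0$ for $T$ tangent to $C$. So $b$ is symmetric. Since $\nu_\alpha\perp N_\alpha$, it is also \emph{trace-free}.

The cluster is \emph{stable} if $Q(u)\ge0$ for every admissible $u$ with $\dot v(u)=0$. Its \emph{index} $\ind\Sg$ is the supremum of the dimensions of spaces of admissible functions on which $Q$ is negative definite; no volume constraint is imposed here. A stable cluster has $\ind\Sg\le k$. A \emph{Jacobi function} is a bounded normal function $J$, smooth on each sheet, such that $Q(J,w)=0$ for all admissible $w$.

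Put $L=\Delta+|\sigma|^2+nK$.

\begin{lem}\label{lem:conf}
If $X$ is a conformal vector field on $M$ and $W=\ip XN$, then $Q(W,w)=-\int_\Sg wLW$ for every admissible $w$. A bounded normal function that agrees near each point of $\Sg\setminus Z$ with the normal component of some Killing field is a Jacobi function.
\end{lem}

\begin{proof}
Integration by parts gives the stated formula with the additional term
\[
-\int_C\sum_\alpha a_\alpha w_\alpha\Bigl\{\frac{\partial W_\alpha}{\partial\nu_\alpha}+\kappa_\alpha\ip X{\nu_\alpha}\Bigr\}.
\]
The expression in braces equals $\ip{D_{\nu_\alpha}X}{N_\alpha}-\ip{D_T\nu_\alpha}{N_\alpha}$, where $T$ is the part of $X$ tangent to $C$. The first term is independent of $\alpha$ because $X$ is conformal. The second is independent of $\alpha$ because the angles are constant. Since $\sum a_\alpha w_\alpha=0$, the additional term vanishes. This computation is local, and $LW=0$ for a Killing field, so the second assertion follows.
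\end{proof}

For any normal function $u$ and any Lipschitz function $\eta$ vanishing near $Z$, the product rule gives
\begin{equation}\label{eq:prod}
Q(\eta u)=Q(u,\eta^2u)+\int_\Sg|\nabla\eta|^2u^2 .
\end{equation}

\begin{lem}\label{lem:drop}
If a stable cluster has a Jacobi function $J$ with $\dot v(J)\ne0$, then $\ind\Sg\le k-1$.
\end{lem}

\begin{proof}
Suppose that $Q$ is negative definite on a $k$-dimensional space $\mathcal U$ of admissible functions. By stability, $\dot v$ is injective on $\mathcal U$. So there are $u_m\in\mathcal U$ with $\dot v(u_m)=\dot v(\eta_mJ)$, and they converge to some $u\ne0$. For large $m$ we have $\eta_m=1$ near the supports of all elements of $\mathcal U$, and hence $Q(u_m,\eta_mJ)=0$. By \eqref{eq:prod},
\[
0\le Q(u_m-\eta_mJ)=Q(u_m)+\int_\Sg|\nabla\eta_m|^2J^2\longrightarrow Q(u)<0,
\]
a contradiction.
\end{proof}

\section{Clifford multiplication and instability}

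Let $S$ be a real inner product space of dimension $d>0$, with a linear map $\gamma\colon E\to\operatorname{End}S$ such that each $\gamma(e)$ is skew and $\gamma(e)^2=-|e|^2$. For example, take the exterior algebra of $E$, with $\gamma(e)$ equal to exterior minus interior multiplication by $e$. Then
\begin{equation}\label{eq:cl}
\ip{\gamma(e)s}{\gamma(e')s}=\ip e{e'}|s|^2,\qquad\ip{\gamma(e)s}s=0\qquad(s\in S).
\end{equation}
We extend $Q$ to $S$-valued normal functions by summing over the components in an orthonormal basis of $S$. On $\Sg_{ij}$ we abbreviate $\gamma(e_{ij})$ to $\gamma$. Like $N$, $H$ and $Y$, it changes sign when $i$ and $j$ are exchanged.

\begin{lem}\label{lem:scalar}
If $\varphi\colon M\to S$ is Lipschitz and vanishes near $Z$, then $\gamma\varphi$ is admissible and
\[
Q(\gamma\varphi)=\int_\Sg\bigl\{|\nabla\varphi|^2-(|\sigma|^2+nK)|\varphi|^2\bigr\}.
\]
\end{lem}

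\begin{proof}
Admissibility follows from $\sum a_\alpha e_\alpha=0$. On each interface $\gamma$ is a constant isometry, so only the integral over $C$ needs attention. The triangles with sides $a_\alpha N_\alpha$ and $a_\alpha e_\alpha$ are congruent. Hence a linear isometry $\iota$ from the normal plane of $C$ into $E$ takes each $N_\alpha$ to $e_\alpha$. In an orthonormal basis $\epsilon_1,\epsilon_2$ of that plane, the coordinates of $X_{\gamma\varphi}$ are $\gamma(\iota\epsilon_1)\varphi$ and $\gamma(\iota\epsilon_2)\varphi$. By \eqref{eq:cl}, these are orthogonal and have length $|\varphi|$. The integrand on $C$ is therefore $|\varphi|^2\operatorname{tr}b=0$.
\end{proof}

Our variations are parametrized by the space
\[
\cP=\{(\xi,\delta)\in\operatorname{Hom}(\LL,S)\times S:\ \xi(\omega)=K\delta\},\qquad\dim\cP=(n+3)d.
\]
For $(\xi,\delta)\in\cP$, the function $\varphi=\xi(p)$ is affine: $\varphi=\tau+\beta x$, with $\tau\in S$ and $\beta$ linear. In $\R^{n+1}$ the parameters $\tau,\beta,\delta$ are independent. On the sphere, $x\in\R^{n+2}$ and $\delta=\tau$. In both cases put
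\[
s=\xi(Y)=\beta N+H\varphi .
\]
We define the normal function
\begin{equation}\label{eq:u}
u=\gamma\varphi+W,\qquad
W=\begin{cases}(x\cdot N)\,\delta&\text{in }\R^{n+1},\\ \beta N&\text{in }\Sp^{n+1}.\end{cases}
\end{equation}
Each component of $W$ is the normal component of a conformal field. On a hypersurface of constant mean curvature,
\begin{equation}\label{eq:lap}
\Delta x=nHN-nKx,\qquad\Delta N=-|\sigma|^2N+nKHx .
\end{equation}
It follows that $LW=-nH\delta$ in $\R^{n+1}$, and that $LW=n(s-H\tau)$ in $\Sp^{n+1}$. Hence
\[
G=|\nabla\varphi|^2-n(H^2+K)|\varphi|^2-\ip{W+2\gamma\varphi}{LW}
\]
is bounded. Apart from the term $-|\so|^2|\varphi|^2$ and the effect of cutting off near $Z$, this is the integrand of $Q(u)$.

\begin{lem}\label{lem:square}
For every stationary cluster and every $(\xi,\delta)\in\cP$,
\[
\int_\Sg G=-n\int_\Sg|s+\gamma\delta|^2 .
\]
\end{lem}

\begin{proof}
First let $M=\R^{n+1}$, and put $\Gamma=\sum_{i\ge1}P_i\operatorname{vol}R_i$. Formula \eqref{eq:first} for $X=x$ gives
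\[
\int_\Sg1=-\int_\Sg H\,x\cdot N=(n+1)\Gamma.
\]
The field $X=\beta^T\varphi$ has $\dv X=|\beta|^2$, the squared Hilbert--Schmidt norm, and $\dv_\Sg X=|\nabla\varphi|^2=|\beta|^2-|\beta N|^2$. For this field, \eqref{eq:first} gives
\[
\int_\Sg|\nabla\varphi|^2=-n\int_\Sg H\ip\varphi{\beta N}=n\Gamma|\beta|^2 .
\]
Consequently
\[
\int_\Sg|\beta N|^2=(n+1)\Gamma|\beta|^2-n\Gamma|\beta|^2=-\int_\Sg H\ip\varphi{\beta N}.
\]
That is, $\int_\Sg\ip{\beta N}s=0$. Therefore
\[
\int_\Sg\bigl\{|\nabla\varphi|^2-nH^2|\varphi|^2\bigr\}=-n\int_\Sg\ip{H\varphi}s=-n\int_\Sg|s|^2 .
\]
Since $a_{ij}e_{ij}=z_i-z_j$, formula \eqref{eq:gg} for constant fields gives $\int_\Sg\gamma\beta N=0$. Thus
\begin{align*}
\int_\Sg G&=-n\int_\Sg|s|^2+n\int_\Sg H(x\cdot N)|\delta|^2+2n\int_\Sg\ip{\gamma H\varphi}\delta\\
&=-n\int_\Sg\bigl\{|s|^2+|\delta|^2-2\ip{\gamma s}\delta\bigr\}=-n\int_\Sg|s+\gamma\delta|^2 .
\end{align*}

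Now let $M=\Sp^{n+1}$. By \eqref{eq:lap}, $\Delta\varphi=n(H\beta N-\varphi+\tau)$. From $\int_\Sg\Delta|\varphi|^2=0$ and $\int_\Sg\Delta\varphi=0$ we get
\begin{gather*}
\int_\Sg\bigl\{|\nabla\varphi|^2-n(H^2+1)|\varphi|^2\bigr\}=-n\int_\Sg\ip\varphi{Hs+\tau},\\
\int_\Sg(\varphi-H\beta N)=\int_\Sg\tau .
\end{gather*}
Hence
\begin{align*}
-\frac1n\int_\Sg G&=\int_\Sg\bigl\{\ip\varphi{Hs+\tau}+\ip{\beta N}{s-H\tau}+2\ip{\gamma\varphi}{s-H\tau}\bigr\}\\
&=\int_\Sg\bigl\{|s|^2+|\tau|^2+2\ip{\gamma\varphi}{s-H\tau}\bigr\}.
\end{align*}
Since $s-H\tau=\beta N+H\beta x$ and $\gamma$ is skew,
\[
\ip{\gamma\varphi}{s-H\tau}=\ip{\gamma\tau}s+\ip{\gamma\beta x}{\beta N}.
\]
The last term has integral zero by \eqref{eq:gg}, because each $x\mapsto\beta^T\gamma(z_i)\beta x$ is a Killing field of the sphere. What remains is $\int_\Sg|s+\gamma\tau|^2$.
\end{proof}

Let $\cN$ be the space of all $(\xi,\delta)\in\cP$ such that
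\begin{equation}\label{eq:null}
\xi(Y_{ij})+\gamma(e_{ij})\delta=0\quad\text{at every point of every }\Sg_{ij}.
\end{equation}

\begin{prop}\label{prop:index}
Let $\Sg$ be a stationary cluster with any number of bubbles. If $\ind\Sg\le n+2$, then $\Sg$ is spherical and
\[
\dim\cN\ge(n+3-\ind\Sg)\,d .
\]
\end{prop}

\begin{proof}
Let $\eta=\eta_m$, let $u$ be as in \eqref{eq:u}, and put $g=\gamma\varphi$. Lemma~\ref{lem:scalar} computes $Q(\eta g)$. By Lemma~\ref{lem:conf} and the product rule,
\begin{align*}
Q(\eta W)&=\int_\Sg\bigl\{-\eta^2\ip W{LW}+|\nabla\eta|^2|W|^2\bigr\},\\
Q(\eta W,\eta g)&=\int_\Sg\bigl\{-\eta^2\ip g{LW}+|\nabla\eta|^2\ip Wg\\
&\qquad\qquad+\eta\ip W{\nabla_{\nabla\eta}g}-\eta\ip{\nabla_{\nabla\eta}W}g\bigr\}.
\end{align*}
For $(\xi,\delta)$ in a bounded set, the functions $\varphi$, $\nabla\varphi$ and $W$ are uniformly bounded, and $|\nabla W|\le c(1+|\so|)$. So the terms containing $\nabla\eta$ contribute to $Q(\eta u)$ at most
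\[
c\int_\Sg\bigl\{|\nabla\eta|^2+|\nabla\eta|+\eta|\nabla\eta||\so||\varphi|\bigr\}
\le\frac12\int_\Sg\eta^2|\so|^2|\varphi|^2+o(1)
\]
as $m\to\infty$. Using Lemma~\ref{lem:square} and the boundedness of $G$, we obtain
\begin{equation}\label{eq:key}
Q(\eta_mu)\le-\frac12\int_\Sg\eta_m^2|\so|^2|\varphi|^2-n\int_\Sg|s+\gamma\delta|^2+o(1),
\end{equation}
uniformly on bounded subsets of $\cP$.

The form $Q$ is nonnegative on the $Q$-orthogonal complement of a maximal negative definite space. This complement has codimension $\ind\Sg$ among the real admissible functions. Requiring all $d$ components of $\eta_mu$ to lie in it imposes at most $d\ind\Sg$ linear conditions on $(\xi,\delta)$. So for each $m$ there is a subspace $\cP_m\subset\cP$ of dimension $(n+3-\ind\Sg)d>0$ on which $Q(\eta_mu)\ge0$. A subsequence of the $\cP_m$ converges to a subspace $\cP_\infty$ of the same dimension. By \eqref{eq:key} and Fatou's lemma, every element of $\cP_\infty$ satisfies
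\[
s+\gamma\delta=0\quad\text{and}\quad|\so||\varphi|=0\quad\text{on }\Sg^*.
\]
In particular $\cP_\infty\subset\cN$.

Take a nonzero element of $\cP_\infty$. Then $\xi\ne0$, since otherwise \eqref{eq:null} would give $\delta=0$ too. Hence the zeros of $\varphi$ lie in a hyperplane or a round hypersphere of $M$. We have $\so=0$ wherever $\varphi\ne0$. We also have $\so=0$ on every open subset of $\Sg^*$ where $\varphi$ vanishes, because such a set is part of that hyperplane or hypersphere. By continuity, $\so=0$ on all of $\Sg^*$.
\end{proof}

\begin{rem}
On the sphere the threshold is sharp for $n\ge2$. The minimal Clifford hypersurfaces are stationary clusters with $k=1$ that are not spherical, and they have index $n+3$.
\end{rem}

\section{The number of components}

In this section $\Sg$ is stationary and spherical. Let $\cY\subset\LL$ be the span of all the values of $Y$. A vector orthogonal to $\omega$ is spacelike unless it is zero, or $M=\R^{n+1}$ and it is a multiple of $\omega$. In $\R^{n+1}$ we cannot have $\omega\perp\cY$, since $H\equiv0$ contradicts \eqref{eq:first} for $X=x$. So the scalar product is positive definite on $(\cY+\R\omega)^\perp$.

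We call a unit vector $\zeta\in(\cY+\R\omega)^\perp$ a \emph{mirror}, and write
\[
\psi=\ip\zeta p,\qquad\Pi=\{p\in M:\psi=0\}.
\]
The set $\Pi$ is a hyperplane or a great sphere. At points of $\Sg^*\cup C$ on $\Pi$ we have $\ip\zeta N=\ip\zeta Y=0$, so the unit normal $\zeta$ of $\Pi$ is tangent to the sheets and to $C$. We do not assume that $\Sg$ is symmetric about $\Pi$.

\begin{lem}\label{lem:alt}
The elements of $\cN$ with $\delta=0$ form a space of dimension $d\dim(\cY+\R\omega)^\perp$. If some element of $\cN$ has $\delta\ne0$, then there is a surjective linear map $\Xi\colon\LL\to E$ with $\Xi(\omega)=0$ and $\Xi(Y_{ij})=e_{ij}$ on every $\Sg_{ij}$. In that case $k\le n+2$.
\end{lem}

\begin{proof}
The elements with $\delta=0$ are the maps $\xi$ that vanish on $\cY+\R\omega$. Suppose that $(\xi,\delta)\in\cN$ has $\delta\ne0$. By \eqref{eq:cl}, the map $e\mapsto\gamma(e)\delta$ identifies $E$ with a subspace of $S$ orthogonal to $\delta$. Let $\Xi$ be $-\xi$ followed by the orthogonal projection onto this subspace. Then $\Xi(\omega)=0$, because $\xi(\omega)=K\delta$, and $\Xi(Y_{ij})=e_{ij}$ by \eqref{eq:null}. The vectors $e_{ij}$ of the nonempty interfaces span $E$ by Lemma~\ref{lem:cut}. So $\Xi$ maps the $(n+2)$-dimensional space $\LL/\R\omega$ onto $E$.
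\end{proof}

\begin{lem}\label{lem:jac}
Let $\theta\colon M\setminus\Sg\to\omega^\perp$ be locally constant and bounded. On $\Sg_{ij}$, let $\theta_{ij}$ be its value on the side of $R_i$ minus its value on the side of $R_j$, divided by $a_{ij}$. If $\ip{\theta_{ij}}{Y_{ij}}=0$ on every interface, then $J_{ij}=\ip{\theta_{ij}}p$ is a Jacobi function.
\end{lem}

\begin{proof}
Near a point of $C$, the three vectors $Y_\alpha$ span a spacelike plane, which cannot contain $\omega$. Since $\sum a_\alpha Y_\alpha=0$ and $\sum a_\alpha\theta_\alpha=0$, we can define a linear map on the span of this plane and $\omega$ by $\Lambda Y_\alpha=\theta_\alpha$ and $\Lambda\omega=0$. The quadratic form $\ip{\Lambda y}y$ vanishes on three different lines of the plane, hence on the whole plane. It then vanishes on the whole span, because $\theta_\alpha\perp\omega$. Therefore $\Lambda$ extends to a skew endomorphism of $\LL$. The Killing field $-\Lambda p$ has normal component
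\[
-\ip{\Lambda p}{N_\alpha}=-\ip{\Lambda p}{Y_\alpha}=\ip p{\theta_\alpha}=J_\alpha .
\]
Near a point of $\Sg^*$ the argument is the same, with a line in place of the plane. Lemma~\ref{lem:conf} now applies.
\end{proof}

\begin{lem}\label{lem:meet}
If $\Sg$ is stable, $k\le n+2$, and $\zeta$ is a mirror, then every component of every region meets $\Pi$.
\end{lem}

\begin{proof}
Suppose that a component $B$ of $R_i$ lies in $\{\psi>0\}$. Then $B$ is bounded, and $\psi>0$ almost everywhere on $\partial B$, because the interfaces are transverse to $\Pi$. Apply Lemma~\ref{lem:jac} with $\theta=\zeta$ on $B$ and $\theta=0$ elsewhere. The resulting Jacobi function $J$ has $\dot v_i(J)<0$. By Lemma~\ref{lem:drop}, $\ind\Sg\le n+1$, so Proposition~\ref{prop:index} gives $\dim\cN\ge2d$. By Lemma~\ref{lem:alt}, either the map $\Xi$ exists or there is a second mirror orthogonal to $\zeta$.

For any $\zeta'\perp\omega$, the field
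\[
X=\ip\zeta p\,\zeta'-\ip{\zeta'}p\,\zeta
\]
is a Killing field, with normal component $\ip XN=\psi\ip{\zeta'}Y$.

If $\Xi$ exists, choose $\epsilon\in E$ with $\ip\epsilon{z_i-z_j}=1$ for all $j\ne i$. Define $\zeta'\perp\omega$ by $\ip{\zeta'}\cdot=\ip\epsilon{\Xi(\cdot)}$. Then $\ip X{N_{ij}}=\psi/a_{ij}>0$ almost everywhere on $\partial B$. This contradicts $\dv X=0$.

If instead $\zeta'$ is a mirror orthogonal to $\zeta$, then $X$ is tangent to $\partial B$ and $\dv(\ip{\zeta'}pX)=\ip{\zeta'}X=\psi$. So $\int_B\psi=0$, again a contradiction.
\end{proof}

\begin{lem}\label{lem:nodal}
If $\zeta$ is a mirror and every region meets $\Pi$, then $\ind\Sg\ge k$.
\end{lem}

\begin{proof}
Since $C$ is transverse to $\Pi$, the closed set $(C\cup Z)\cap\Pi$ has $\Ha^{n-1}$ measure zero, and so it does not disconnect $\Pi$. Hence the interfaces that meet $\Pi$ form a connected graph on $\{0,\dots,k\}$. Choose a smooth function $\chi\ge0$, compactly supported in $\Sg^*$, that is positive at some point of each nonempty $\Sg_{ij}\cap\Pi$.

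For $c\in\R^{k+1}$ with $c_0=0$, put $f_{ij}=(c_i-c_j)/a_{ij}$. Lemma~\ref{lem:jac}, with $\theta=c_i\zeta$ on $R_i$, shows that $f\psi$ is a Jacobi function. Let $\psi_+=\max(\psi,0)$. By \eqref{eq:prod},
\[
Q(\eta_mf\psi_+)=Q(f\psi,\eta_m^2f\psi_+)+\int_\Sg|\nabla\eta_m|^2f^2\psi_+^2\longrightarrow0 .
\]
For large $m$, integration by parts on $\{\psi>0\}$ gives
\[
Q(\eta_mf\psi_+,f\chi)=-\sum_{i<j}a_{ij}f_{ij}^2\int_{\Sg_{ij}\cap\Pi}\chi\,d\Ha^{n-1},
\]
which is a negative definite form in $c$. Fix $t>0$ small, and then $m$ large. Then $Q(f(\eta_m\psi_+ +t\chi))$ is negative definite in $c$ as well.
\end{proof}

\begin{prop}\label{prop:conn}
A stable cluster of $k\le n+2$ bubbles has connected regions and index exactly $k$.
\end{prop}

\begin{proof}
We know that $\ind\Sg\le k$, so $\Sg$ is spherical by Proposition~\ref{prop:index}.

If a region $R_i$ is disconnected, split it into two nonempty disjoint open sets. Give one of them the vertex $z_i$. Give the other the point obtained by turning $z_i$ through a right angle, about the affine span of the remaining vertices, into a new dimension. The resulting $k+2$ points are affinely independent, and every existing interface keeps its cost. After renumbering and translating the vertices, we have a stationary cluster of $k+1$ bubbles with the same set $\Sg$, the same space $\cY$ and the same form $Q$.

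Let $\Sg'$ be either this cluster or the original one, and let $l\in\{k,k+1\}$ be its number of bubbles. It suffices to prove that $\ind\Sg\ge l$.

If there is a mirror, every region of $\Sg'$ meets $\Pi$, by Lemma~\ref{lem:meet} for $\Sg$. Lemma~\ref{lem:nodal} for $\Sg'$ then gives $\ind\Sg\ge l$.

If there is no mirror, apply Proposition~\ref{prop:index} and Lemma~\ref{lem:alt} to $\Sg'$, with its own Clifford module. The space $\cN$ is nonzero, and the map $(\xi,\delta)\mapsto\delta$ is injective on it. Hence $l\le n+2$. Also $\dim\cN\le d$, which forces $\ind\Sg\ge n+2\ge l$.
\end{proof}

\section{Voronoi structure and rigidity}

\begin{prop}\label{prop:vor}
A stationary spherical cluster of $k\le n+2$ bubbles with connected regions is a spherical Voronoi cluster. The vectors in \eqref{eq:vor} can be chosen with $Y_0=0$ and $Y_i-Y_j=a_{ij}Y_{ij}$ on every $\Sg_{ij}$.
\end{prop}

\begin{proof}
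Near each point of $M\setminus Z$ there is a locally constant $\LL$-valued function on the complement of $\Sg$ that jumps by $a_{ij}Y_{ij}$ from $R_j$ to $R_i$. At points of $C$ this uses $\sum a_\alpha Y_\alpha=0$. The function is unique up to an additive constant, and $M\setminus Z$ is simply connected, so there is such a function on all of $M\setminus\Sg$. It has a single value $Y_i$ on each region, and we may take $Y_0=0$. Put $y_i=\ip{Y_i}\cdot$.

Since $k\le n+2$, some $\zeta\ne0$ is orthogonal to all the $Y_i$; it need not be orthogonal to $\omega$. The $y_i$ descend to linear functions on the $(n+2)$-dimensional space $\LL/\R\zeta$. Regard subsets of $M$ as unions of rays in the half of the null cone that contains $M$. In the Euclidean case, add the ray through $\omega$ to $R_0$.

Let $D$ be a component of the part of this half-cone where $\ip\zeta\cdot\ne0$. The projection to $\LL/\R\zeta$ maps $D$ diffeomorphically onto an open cone $U$, as one sees by intersecting lines parallel to $\zeta$ with the null cone. There are three cases.
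\begin{itemize}
\item If $\zeta$ is timelike, $D$ is the whole half-cone and $U$ is the complement of the origin.
\item If $\zeta$ is null, $D$ omits one ray and $U$ is an open half-space.
\item If $\zeta$ is spacelike, there are two components $D$, the two sides of the sphere $\Pi=\{\ip\zeta p=0\}$. For each of them, $U$ is the solid future cone in $\zeta^\perp$, and $\partial U\setminus\{0\}$ corresponds to $\Pi$.
\end{itemize}
We identify $D$ with $U$. Let $I$ be the set of indices of the regions that meet $D$.

Take distinct $i,j\in I$ and generic points of $R_i\cap D$ and $R_j\cap D$. The segment in $U$ that joins them misses $C\cup Z$. It crosses the interfaces, which lie in finitely many hyperplanes, transversely and finitely often. Along the segment, the function equal to $y_l$ on $R_l$ is continuous and piecewise linear. Its slope increases strictly at each crossing, because $\ip Y\cdot$ is positive on the side to which $N$ points. There is at least one crossing, so $y_j>y_i$ at the endpoint in $R_j$. By symmetry, $y_i>y_j$ at the other endpoint.

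Thus $y_i-y_j$ takes both signs on $M$, so $Y_i-Y_j$ is spacelike and $y_i-y_j$ changes sign at each of its zeros. Since $y_i\ge y_j$ on the open set $R_i\cap D$, the inequality is strict there. Conversely, the open subset of $D$ where $y_i$ is strictly largest among the $y_j$, $j\in I$, meets no other region. It therefore misses $\Sg^*$, and by density it misses $\Sg$. Hence
\begin{equation}\label{eq:side}
R_i\cap D=\{y_i>y_j\text{ for all }j\in I\setminus\{i\}\}\cap D .
\end{equation}
If every region meets every component $D$, the same argument on all of $M$ gives \eqref{eq:vor}.

It remains to exclude the case in which $\zeta$ is spacelike and some $R_i$ meets only one side $D$. At points of $\Sg^*\cup C$ on $\Pi$, the normal of $\Pi$ is tangent to the sheets and to $C$, so all adjacent regions meet both sides. Hence $\overline{R_i}\cap\Pi\subset Z$.

Let $O\subset\LL/\R\zeta$ be the open convex cone defined by the inequalities in \eqref{eq:side}. It meets the convex set $U$, so $\overline O\cap\partial U$ lies in the closure of $O\cap U$, and hence in the cone over $Z$. In particular the relatively open subset $O\cap\partial U$ of $\partial U$ is empty, and $O\subset U$. Since $U$ contains no line, the functions $y_i-y_j$, $j\in I\setminus\{i\}$, span the dual space. So $k=n+2$, the set $I$ contains every index, and these functions form a basis.

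For any distinct $j,l\ne i$, the face of $\overline O$ on which $y_i=y_j=y_l$ has dimension $n$. Because $\Ha^{n-1}(Z)=0$, its relative interior contains a point of $U$. By \eqref{eq:side}, all three of $\Sg_{ij}$, $\Sg_{il}$ and $\Sg_{jl}$ occur near that point. Thus all interfaces are nonempty, and $\ip{Y_j-Y_l}{Y_j-Y_l}=|z_j-z_l|^2$ for all $j,l$. The $Y_j$ then span a positive definite subspace of dimension $n+2$. This subspace must be $\zeta^\perp$, which is impossible for spacelike $\zeta$.
\end{proof}

\begin{prop}\label{prop:flex}
Under the hypotheses of Proposition~{\rm\ref{prop:vor}}, if some interface is empty, then there is a Jacobi function that is not the normal component of a Killing field.
\end{prop}

\begin{proof}
Let $\Theta$ be the space of tuples $\theta_0=0$, $\theta_1,\dots,\theta_k\in\omega^\perp$ with $\ip{\theta_i-\theta_j}{Y_i-Y_j}=0$ whenever $\Sg_{ij}\ne\emptyset$. Since an interface is missing,
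\[
\dim\Theta>k(n+2)-\tfrac12k(k+1)=\sum_{t=1}^k(n+2-t).
\]
By Lemma~\ref{lem:jac}, each element of $\Theta$ gives a Jacobi function. If this function vanishes on a nonempty $\Sg_{ij}$, then $\theta_i-\theta_j$ is both parallel and orthogonal to the unit vector $Y_{ij}$, and so it is zero. By Lemma~\ref{lem:cut}, different elements of $\Theta$ therefore give different Jacobi functions.

The normal component of the Killing field $-\Lambda p$ comes from $\theta_i=\Lambda Y_i$. Renumber the $Y_i$ so that $Y_1,\dots,Y_r,\omega$ is a basis of $\cY+\R\omega$; then $r\le k$. The tuple $(\Lambda Y_i)$ is determined by $\Lambda Y_1,\dots,\Lambda Y_r\in\omega^\perp$. These vectors satisfy the $r(r+1)/2$ conditions
\[
\ip{\Lambda Y_i}{Y_j}+\ip{\Lambda Y_j}{Y_i}=0\qquad(1\le i\le j\le r),
\]
which are independent because $Y_1,\dots,Y_r,\omega$ are. So the Killing fields account for a subspace of dimension at most $\sum_{t=1}^r(n+2-t)$. Since $r\le k\le n+2$, this is less than $\dim\Theta$.
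\end{proof}

\section{Proof of the stable double bubble conjecture}

\begin{thm}\label{th:main}
Let $\Sg$ be a stable cluster of $k\le n+2$ bubbles in $\R^{n+1}$ or $\Sp^{n+1}$, whose costs are the edge lengths of a nondegenerate Euclidean simplex. Then all $k+1$ regions are connected, and $\Sg$ is a spherical Voronoi cluster of index $k$. If every two regions share an interface, then $\Sg$ is standard. Otherwise $\Sg$ has a Jacobi function $J$ with $\dot v(J)=0$ that is not the normal component of a Killing field.
\end{thm}

\begin{proof}
Stability gives $\ind\Sg\le k\le n+2$, so $\Sg$ is spherical by Proposition~\ref{prop:index}. By Proposition~\ref{prop:conn}, its regions are connected and its index is $k$. By Proposition~\ref{prop:vor}, it is a spherical Voronoi cluster with $\ip{Y_i-Y_j}{Y_i-Y_j}=a_{ij}^2$ whenever $\Sg_{ij}\ne\emptyset$. So it is standard if no interface is empty. Otherwise Proposition~\ref{prop:flex} provides $J$. Since the index is $k$, Lemma~\ref{lem:drop} shows that $\dot v(J)=0$.
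\end{proof}

\begin{cor}\label{cor:double}
In $\R^{n+1}$ or $\Sp^{n+1}$, $n\ge1$, and for any costs satisfying the strict triangle inequalities, a stable double bubble is either standard or the union of two round spheres with at most one common point.
\end{cor}

\begin{proof}
The three costs are the sides of a triangle, so Theorem~\ref{th:main} applies. Suppose that $\Sg$ is not standard. Then one interface is empty, and hence $C=\emptyset$. The other two interfaces are nonempty by Lemma~\ref{lem:cut}. Each lies in a single sphere or hyperplane $F$, and it is open and closed in $F\setminus Z$. This set is connected, because $\Ha^{n-1}(Z)=0$. So the interface is all of $F\setminus Z$, and $F$ is a sphere because $\Sg$ is compact. The two spheres can meet only in $Z$, so they are disjoint or tangent.
\end{proof}

\begin{rem}
The corollary contains the main theorem of \cite{HMRR}. A least-area double bubble in $\R^3$ is a stable cluster. It is not a pair of spheres, since these could be moved into contact to give a minimizer that violates Taylor's regularity theorem \cite{T}. Standard double bubbles are stable because they minimize, and a pair of disjoint spheres is stable because each sphere is. So both alternatives in the corollary occur.
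\end{rem}

\end{document}
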